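\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sn}{\mathbb S^n}
\newcommand{\Hk}{\mathscr H_k}
\newcommand{\X}{\mathscr X}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Best constants in Sogge's inequality]
{Symmetry of maximizers and best constants in Sogge's inequality for
spherical harmonics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the inequality
\[
\|Y\|_{L^q(\Sn)}\le \mathbf S(n,k,q)\,\|Y\|_{L^2(\Sn)}
\]
for spherical harmonics $Y$ of degree $k$. For $n\ge4$, every real
$q\ge 3+4/(n-3)$ and every $k$, we find the best constant and show that the
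zonal harmonics are the only maximizers. For $n=2,3$ the same holds above an
exponent that does not depend on $k$. The main step is a symmetry theorem for
local maximizers that requires neither a positive kernel nor a rearrangement.
Letting $n\to\infty$ gives the best $L^2$--$L^q$ constant on each Wiener
chaos for all $q\ge3$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Hk$ be the space of spherical harmonics of degree $k\ge1$ on the unit
sphere $\Sn\subset\R^{n+1}$, $n\ge2$. Our subject is the best constant, and
the cases of equality, in the reverse H\"older inequality
\begin{equation}\label{main}
\|Y\|_q\le \mathbf S(n,k,q)\,\|Y\|_2,\qquad Y\in\Hk .
\end{equation}
The exponent lies in the range $2<q<\infty$, and the norms refer to the
rotation-invariant probability measure $\sigma$. Equivalently,
$\mathbf S(n,k,q)$ is the $L^2\to L^q$ norm of the projection $\Pi_k$ onto the
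$k$-th eigenspace of the Laplacian.

Sogge \cite{sogge} found its order of growth. For fixed $n$ and $q$,
\begin{equation}\label{sogge}
\mathbf S(n,k,q)\asymp
\begin{cases}
k^{\frac{n-1}{2}\left(\frac12-\frac1q\right)}, & 2<q\le q_c,\\[2pt]
k^{\frac{n-1}{2}-\frac nq}, & q\ge q_c,
\end{cases}
\qquad q_c=\frac{2(n+1)}{n-1}.
\end{equation}
The first rate is realized by $(x_1+ix_2)^k$ and the second by the zonal
harmonics. Bounds independent of the dimension are due to Duoandikoetxea
\cite{duo}, and orders of growth for other pairs of exponents to Dai, Feng and
Tikhonov \cite{dft}. The exact extremal problem goes back to Stanton and
Weinstein \cite{sw}, who studied it locally for $n=2$ and $q=4$. At $q=\infty$
it is solved by the zonal harmonics, by the Cauchy--Schwarz inequality. We know
of no published solution, valid for all degrees, at any finite $q>2$.

The flat counterpart of \eqref{main} is the Fourier extension inequality
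\[
\|\widehat{f\sigma}\|_{L^q(\R^n)}\le C\|f\|_{L^2(\mathbb S^{n-1})},
\]
and the closest earlier results concern it. Constants were shown to be
maximizers by Foschi \cite{foschi} for $n=3$ and $q=4$, by Carneiro and
Oliveira e Silva \cite{cos} for $4\le n\le7$ and $q=4$, by Oliveira e Silva and
Quilodr\'an \cite{osq} for $3\le n\le 7$ and larger even $q$, and by Tang and Xu
\cite{tx} for $n=3$ and all $q>4$. These works start from the convolution
structure of even exponents, which has no direct analogue in $\Hk$.

The Gaussian counterpart is the inequality
\begin{equation}\label{nelson}
\|F\|_q\le (q-1)^{k/2}\|F\|_2
\end{equation}
on the $k$-th Wiener chaos, a consequence of hypercontractivity (see
\cite[Chapter 5]{janson}). The constant in \eqref{nelson} is not optimal. For
even integers $q$, the diagram formula shows that the optimal one is attained by
the Hermite polynomial in one variable.

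A real maximizer $u$ for \eqref{main} exists by compactness, and satisfies
\begin{equation}\label{el0}
\Pi_k\big(|u|^{q-2}u\big)=\lambda u
\end{equation}
for some $\lambda>0$. To identify $u$, it is enough to show that it has an axis
of symmetry. The kernel of $\Pi_k$ changes sign, and $\Hk$ is preserved neither
by rearrangement nor by cutting and reflecting. The usual routes to symmetry of
ground states (see, for instance, \cite{maris}) are therefore closed.

\begin{remark}
For $2<q<q_c$ and large $k$, the zonal harmonics fall short of the rate
\eqref{sogge}. Maximizers then have no axis of symmetry, so some lower bound on
$q$ is necessary.
\end{remark}

The argument is arranged as follows. In Section \ref{identities}, the
Euler--Lagrange equation is differentiated twice along rotations. This evaluates
certain sums of second variations exactly. In Section \ref{symmetry}, the
resulting identity is shown to exclude every local maximizer without an axis of
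symmetry, provided that
\begin{equation}\label{range}
n\ge4\qquad\text{and}\qquad q\ge 3+\frac4{n-3}.
\end{equation}
This holds for any rotation-invariant space of polynomials with any
rotation-invariant inner product (Theorem \ref{symthm}).

The best constants are obtained in Section \ref{constants}. Under \eqref{range},
and in every degree, the zonal harmonics are the only maximizers in
\eqref{main} (Theorem \ref{sharp}). For example, this covers all real $q\ge4$
when $n\ge7$. A separate argument treats $n=2$ and $n=3$ for large $q$, again
uniformly in the degree (Theorem \ref{low}). In Section \ref{gauss}, the limit
$n\to\infty$ gives the sharp form of \eqref{nelson} for all real $q\ge3$.

Two of the devices used are borrowed. Summing the second variation over a family
of test functions supplied by the geometry is the method of Lawson and Simons
\cite{ls}, and Frank and Lieb \cite{fl} used a method of this kind to find sharp
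constants. The choice of frame in Lemma \ref{frame} is an isotropic position,
obtained by minimizing over the special linear group as in \cite{barthe,kn}.

\begin{remark}
The threshold in \eqref{range} is not claimed to be optimal. The exponents
between $q_c$ and that threshold are not treated here, and for $n=2,3$ our
threshold is not made explicit.
\end{remark}

\medskip
\noindent{\bf Notation and Preliminaries.} Throughout, $N=n+1$, and integrals
without a stated domain are over $\Sn$ with respect to $\sigma$. A function on
$\Sn$ is \emph{zonal} if it depends only on $x\cdot e$ for some $e\in\Sn$. Let
$Z_k$ be the Gegenbauer polynomial of degree $k$ and index $(n-1)/2$, normalized
by $Z_k(1)=1$, and let $d_k=\dim\Hk$. The elements of $\Hk$ that are zonal about
$e$ are the multiples of $Z_k(x\cdot e)$, and
\begin{equation}\label{repro}
Y(e)=d_k\int Y(x)Z_k(x\cdot e),\qquad Y\in\Hk
\end{equation}
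(see \cite[Chapter IV]{stw}).

For $a,b\in\R^N$, put
\[
\Omega(a,b)=(a\cdot x)\,b\cdot\nabla-(b\cdot x)\,a\cdot\nabla .
\]
Real linear combinations of these operators are called \emph{rotation fields}.
They are tangent to $\Sn$, and their flows preserve $\sigma$. If $e,a,b$ are
orthonormal, then
\begin{equation}\label{comm}
[\Omega(e,a),\Omega(e,b)]=-\Omega(a,b).
\end{equation}
For a matrix $M$, write $|M|^2=\sum_{i,j}M_{ij}^2$.

The letter $\X$ denotes a non-zero, finite-dimensional, $SO(N)$-invariant space
of real polynomial functions on $\Sn$, equipped with an $SO(N)$-invariant inner
product $(\cdot,\cdot)$ and its norm $\|\cdot\|$. Rotation fields act on $\X$ as
skew-adjoint operators.

\section{Integral identities}\label{identities}

In this section and the next, $q>3$ and $u\ne0$ is a local maximizer of
$\|g\|_q/\|g\|$ on $\X\setminus\{0\}$. After multiplying $u$ and the inner
product by constants, we may suppose that
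\[
\int|u|^q=(u,u)=1 .
\]
The zero set of $u$ has measure zero, and the Euler--Lagrange equation reads
\begin{equation}\label{el}
\int|u|^{q-2}u\,g=(u,g),\qquad g\in\X .
\end{equation}
Define two symmetric bilinear forms on $\X$ by
\begin{align*}
L(g,h)&=\frac1{q-2}\Big((g,h)-(q-1)\int|u|^{q-2}gh\Big),\\
Q(g,h)&=L(g,h)+(u,g)(u,h),
\end{align*}
and write $L(g)=L(g,g)$ and $Q(g)=Q(g,g)$.

\begin{lemma}\label{var}
The form $Q$ is positive semidefinite. For all rotation fields $A,B$ and all
$g\in\X$,
\begin{gather}
L(Au,g)=0,\label{first}\\
L(ABu,g)=(q-1)\int|u|^{q-4}u\,(Au)(Bu)\,g .\label{second}
\end{gather}
\end{lemma}

\begin{proof}
If $(u,g)=0$, then $\int|u+tg|^q\le(1+t^2\|g\|^2)^{q/2}$ for small $t$.
Comparing the terms of order $t^2$ gives $Q(g)=L(g)\ge0$. By \eqref{el},
$L(u,g)=-(u,g)$ for every $g$, so $Q(u,\cdot)=0$. Hence $Q\ge0$ on $\X$.

By rotation invariance, $e^{sA}e^{tB}u$ satisfies \eqref{el} for all real $s,t$.
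The function $y\mapsto|y|^{q-2}y$ is of class $C^2$ because $q>3$. Applying
$\partial_s$ at $s=t=0$ gives \eqref{first}, and applying $\partial_s\partial_t$
gives \eqref{second}.
\end{proof}

For rotation fields $A,B,C,D$, set $[AB\,|\,CD]=L(ABu,CDu)$. By \eqref{second}
and the symmetry of $L$, this bracket is unchanged when $A$ and $B$, or $C$ and
$D$, or the two pairs, are interchanged.

\begin{lemma}\label{cross}
The function $|u|^{q-4}(Au)(Bu)(Cu)(Du)$ is integrable, and
\begin{equation}\label{three}
\begin{split}
[AB\,|\,CD]&+[AC\,|\,BD]+[AD\,|\,BC]\\
&=-(q-1)(q-3)\int|u|^{q-4}(Au)(Bu)(Cu)(Du).
\end{split}
\end{equation}
In particular,
\begin{equation}\label{upper}
Q(A^2u)\le\|Au\|^4 .
\end{equation}
\end{lemma}

\begin{proof}
For every $\psi\in C^1(\R)$, integration by parts yields
\begin{equation}\label{ibp}
\int\psi(u)\,D\big((Au)(Bu)(Cu)\big)=-\int\psi'(u)(Au)(Bu)(Cu)(Du).
\end{equation}
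If $q\ge4$, take $\psi(y)=|y|^{q-4}y$ and expand the left side. By
\eqref{second}, the result is \eqref{three}.

If $3<q<4$, take $\psi_\epsilon(y)=y(y^2+\epsilon)^{(q-4)/2}$. For $y\ne0$,
\[
|\psi_\epsilon(y)|\le|y|^{q-3},\qquad
0\le\psi_\epsilon'(y)\le|y|^{q-4},\qquad
\lim_{\epsilon\to0}\psi_\epsilon'(y)=(q-3)|y|^{q-4}.
\]
Fatou's lemma, applied to \eqref{ibp} with four equal fields, shows that
$|u|^{q-4}(Au)^4$ is integrable for each $A$. H\"older's inequality covers four
different fields, and dominated convergence in \eqref{ibp} gives \eqref{three}.

Finally, \eqref{three} with four equal fields shows that $L(A^2u)\le0$. Since
$(u,A^2u)=-\|Au\|^2$, this is \eqref{upper}.
\end{proof}

We now sum \eqref{three} over a family of fields.

\begin{definition}
An array $(A_{ij})_{1\le i,j\le N}$ of rotation fields is \emph{admissible} if
$A_{ji}=-A_{ij}$ and the matrix $v=(A_{ij}u)$ has rank at most two at every
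point of $\Sn$. With such an array we associate
\[
G_{ij}=\sum_l(A_{il}u,A_{jl}u),\qquad
w_{ij}=\sum_lA_{il}A_{jl}u,\qquad w=\sum_iw_{ii},
\]
and
\[
\Phi=(q-1)(q-3)\int|u|^{q-4}|v|^4 .
\]
\end{definition}

\begin{theorem}\label{sumrule}
Every admissible array satisfies
\begin{equation}\label{rule}
8\sum_{i,j}Q(w_{ij})-Q(w)+\Phi=8|G|^2-(\tr G)^2 .
\end{equation}
If in addition $\tr G=1$, then
\begin{equation}\label{bounds}
0\le Q(w)\le1\qquad\text{and}\qquad\Phi>\frac{q-3}{q-1}.
\end{equation}
\end{theorem}

\begin{proof}
A real skew matrix of rank at most two has the form $v_{ij}=y_iz_j-y_jz_i$.
Consequently
\begin{equation}\label{plucker}
v_{il}v_{jp}-v_{jl}v_{ip}=v_{ij}v_{lp},\qquad
\sum_{i,j,l,p}v_{il}v_{jl}v_{ip}v_{jp}=\tfrac12|v|^4 .
\end{equation}
Introduce the sums
\begin{gather*}
\Sigma_0=L(w),\qquad \Sigma_1=\sum_{i,j}L(w_{ij}),\\
\Sigma_2=\sum_{i,j,l,p}[A_{ij}A_{lp}\,|\,A_{ij}A_{lp}],\qquad
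\Sigma_3=\sum_{i,j,l,p}[A_{il}A_{jp}\,|\,A_{jl}A_{ip}].
\end{gather*}
Use \eqref{three} with $(A,B,C,D)=(A_{ij},A_{ij},A_{lp},A_{lp})$ and sum over
all indices. This gives
\begin{equation}\label{id1}
\Sigma_0+2\Sigma_2=-\Phi .
\end{equation}
Next use $(A,B,C,D)=(A_{il},A_{jl},A_{ip},A_{jp})$. The first bracket sums to
$\Sigma_1$. So does the second, because $\sum_iA_{il}A_{ip}u=w_{lp}$. By
\eqref{plucker},
\begin{equation}\label{id2}
2\Sigma_1+\Sigma_3=-\tfrac12\Phi .
\end{equation}
The first relation in \eqref{plucker}, inserted in \eqref{second}, shows that
\[
L\big(A_{il}A_{jp}u-A_{jl}A_{ip}u-A_{ij}A_{lp}u,\;g\big)=0,\qquad g\in\X .
\]
Hence $L(A_{il}A_{jp}u-A_{jl}A_{ip}u)=L(A_{ij}A_{lp}u)$. Summation gives
\begin{equation}\label{id3}
2\Sigma_2-2\Sigma_3=\Sigma_2 .
\end{equation}
Eliminating $\Sigma_2$ and $\Sigma_3$ from \eqref{id1}--\eqref{id3}, we obtain
\[
8\Sigma_1-\Sigma_0=-\Phi .
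\]
Since $(u,w_{ij})=-G_{ij}$, we have $\Sigma_1=\sum Q(w_{ij})-|G|^2$ and
$\Sigma_0=Q(w)-(\tr G)^2$. This proves \eqref{rule}.

Suppose now that $\tr G=1$. The triangle inequality for the seminorm $Q^{1/2}$
and \eqref{upper} give
\[
Q(w)^{1/2}\le\sum_{i,l}Q(A_{il}^2u)^{1/2}\le\sum_{i,l}\|A_{il}u\|^2=1 .
\]
By \eqref{first} and the Cauchy--Schwarz inequality,
\[
1=(q-1)\int|u|^{q-2}|v|^2\le(q-1)\Big(\int|u|^{q-4}|v|^4\Big)^{1/2}.
\]
Equality would force $|v|^2=cu^2$ on $\Sn$ with $c>0$. That is impossible,
because $v$ vanishes where $|u|$ is largest. The inequality is therefore strict,
and \eqref{bounds} follows.
\end{proof}

\section{Symmetry}\label{symmetry}

For the array $A_{ij}=x_i\partial_j-x_j\partial_i$, the right side of
\eqref{rule} may be too large to be of use. There is, however, a wide choice of
admissible arrays. The next lemma shows that only a zonal function prevents us
from making $|G|^2$ small.

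\begin{lemma}\label{frame}
Let $N\ge5$ and suppose that $u$ is not zonal. Then there is an admissible array
such that, with $\kappa=|G|^2$,
\begin{equation}\label{balanced}
\tr G=1,\qquad \sum_{i,j}G_{ij}w_{ij}=\kappa w,\qquad
8\kappa-1\le\frac2{N-2}.
\end{equation}
\end{lemma}

\begin{proof}
Call a subspace $E\subset\R^N$ \emph{inactive} if $\Omega(a,b)u=0$ for all
$a,b\in E$. This means that $u$ is invariant under $SO(E)$. Let $m$ be the
largest dimension of an inactive subspace. Lines are inactive and $u$ is not
zonal, so $1\le m\le N-2$.

Let $f_1,\dots,f_{m+1}$ be orthonormal. If $\Omega(f_1,f_j)u=0$ for all $j$,
then \eqref{comm} shows that their span is inactive, contrary to the choice of
$m$. By compactness, there is a $c>0$ such that
\begin{equation}\label{active}
\sum_{j=2}^{m+1}\|\Omega(f_1,f_j)u\|^2\ge c
\end{equation}
for all such orthonormal systems.

\medskip
\noindent\emph{Case 1: $m<N/2$.} For $M\in SL(N,\R)$ with columns
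$a_1,\dots,a_N$, put
\[
A_{ij}=\Omega(a_i,a_j),\qquad J(M)=\sum_{i,j}\|A_{ij}u\|^2 .
\]
The array is admissible, since
\[
A_{ij}u=(a_i\cdot x)(a_j\cdot\nabla u)-(a_j\cdot x)(a_i\cdot\nabla u).
\]
The expression $J(M)$ does not change when $M$ is multiplied on the right by an
orthogonal matrix. Let $s_1\ge\dots\ge s_N>0$ be the singular values of $M$, and
let $f_1,\dots,f_N$ be corresponding left singular vectors. We have
$1=\det M\le s_1^ms_{m+1}^{N-m}$. Together with \eqref{active}, this yields
\[
J(M)=\sum_{i,j}s_i^2s_j^2\|\Omega(f_i,f_j)u\|^2
\ge c\,s_1^2s_{m+1}^2\ge c\,s_1^{2(N-2m)/(N-m)} .
\]
The last exponent is positive, so $J$ attains a positive minimum on $SL(N,\R)$.
At a minimum point, every traceless matrix $T$ satisfies
\[
0=\frac{d}{dt}\Big|_{t=0}J(Me^{tT})=4\sum_{i,j}T_{ji}G_{ij}.
\]
Thus $G$ is a positive multiple of the identity. Multiplying the array by a
constant, we arrange that $G=I/N$. Then $\kappa=1/N$, and the first two
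conditions in \eqref{balanced} hold. The third is equivalent to $(N-4)^2\ge0$.

\medskip
\noindent\emph{Case 2: $N/2\le m\le N-2$.} Let $E$ be inactive of dimension $m$,
and put $r=N-m$, so that $2\le r\le m$. Choose an orthonormal basis
$a_{r+1},\dots,a_N$ of $E$. By \eqref{active}, the quadratic form
\[
a\longmapsto\sum_{j>r}\|\Omega(a,a_j)u\|^2
\]
is positive definite on $E^\perp$. Choose a basis $a_1,\dots,a_r$ of $E^\perp$
in which its matrix is $I_r/(2r)$. Set $A_{ij}=\Omega(a_i,a_j)$ if exactly one
of $i,j$ exceeds $r$, and $A_{ij}=0$ otherwise.

Since $E$ is inactive, the projections of $x$ and $\nabla u(x)$ onto $E$ are
linearly dependent at every point. The block $(A_{ij}u)_{i\le r<j}$ therefore has
rank at most one, and the array is admissible.

The matrix $G$ is block diagonal, and its two blocks have the same trace. The
first block is $I_r/(2r)$. The second is the matrix of the quadratic form
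$b\mapsto\sum_{i\le r}\|\Omega(a_i,b)u\|^2$ on $E$. This form is
$SO(E)$-invariant, because $u$ and the inner product are. Hence the second block
is $I_m/(2m)$, and
\[
\kappa=\frac14\Big(\frac1r+\frac1m\Big)\le\frac14\Big(\frac12+\frac1{N-2}\Big).
\]
This is the third condition in \eqref{balanced}. Lastly,
\[
\sum_{i\le r}w_{ii}=\sum_{i\le r<j}A_{ij}^2u=\sum_{j>r}w_{jj}=\frac w2,
\]
which gives the second.
\end{proof}

\begin{theorem}\label{symthm}
Let $n\ge4$ and $3+\frac4{n-3}\le q<\infty$. Let $\X$ be a finite-dimensional
rotation-invariant space of real polynomial functions on $\Sn$, with a
rotation-invariant Hilbert norm $\|\cdot\|$. Then every local maximizer of
$\|g\|_q/\|g\|$ on $\X\setminus\{0\}$ is zonal.
\end{theorem}

\begin{proof}
Suppose that a local maximizer $u$ is not zonal, and take the array provided by
Lemma \ref{frame}. By \eqref{balanced} and the Cauchy--Schwarz inequality,
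\[
\kappa^2Q(w)=Q\Big(\sum_{i,j}G_{ij}w_{ij}\Big)\le\kappa\sum_{i,j}Q(w_{ij}).
\]
Identity \eqref{rule} therefore implies $\Phi\le(8\kappa-1)\big(1-Q(w)\big)$.
With \eqref{bounds} and \eqref{balanced}, this gives
\[
\frac{q-3}{q-1}<\Phi\le\frac2{N-2}=\frac2{n-1}.
\]
Hence $q<3+\frac4{n-3}$, contrary to hypothesis.
\end{proof}

\begin{remark}
The eigenvalue equation has not been used. Theorem \ref{symthm} applies equally
to any finite sum of the spaces $\Hk$, such as the polynomials of degree at most
$k$, with the $L^2$ norm or any Sobolev norm $H^s$.
\end{remark}

\section{Best constants}\label{constants}

By \eqref{repro}, the function $Z_k(x\cdot e)$ has $L^2$ norm $d_k^{-1/2}$. The
quotient $\|Y\|_q/\|Y\|_2$ for a zonal harmonic is therefore
\[
\mathbf Z(n,k,q)=d_k^{1/2}
\left(\frac{\int_{-1}^1|Z_k(t)|^q(1-t^2)^{(n-2)/2}\,dt}
{\int_{-1}^1(1-t^2)^{(n-2)/2}\,dt}\right)^{1/q}.
\]

\begin{theorem}\label{sharp}
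Let $n\ge4$, $3+\frac4{n-3}\le q<\infty$ and $k\ge1$. Then every complex-valued
$Y\in\Hk$ satisfies
\begin{equation}\label{sharpineq}
\|Y\|_q\le\mathbf Z(n,k,q)\,\|Y\|_2 .
\end{equation}
Equality holds if and only if $Y(x)=\alpha Z_k(x\cdot e)$ for some
$\alpha\in\mathbb C$ and $e\in\Sn$.
\end{theorem}

\begin{proof}
Let $\X$ consist of the real elements of $\Hk$, with the $L^2$ inner product. A
maximizer exists, and every maximizer is zonal by Theorem \ref{symthm}. This
proves the theorem for real $Y$.

For $Y=Y_1+iY_2$ with $Y_1,Y_2$ real,
\[
\|Y\|_q^2=\|Y_1^2+Y_2^2\|_{q/2}\le\|Y_1\|_q^2+\|Y_2\|_q^2
\le\mathbf Z(n,k,q)^2\|Y\|_2^2 .
\]
If equality holds, then $Y_1^2$ and $Y_2^2$ are linearly dependent, because
$q/2>1$. By real analyticity, so are $Y_1$ and $Y_2$. Thus $Y$ is a complex
multiple of a real maximizer.
\end{proof}

Theorem \ref{symthm} says nothing about $n=2$ and $n=3$. In these dimensions we
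argue by perturbation from $q=\infty$, with estimates that are uniform in $k$.
The proof of the following lemma uses the classical energy function of Sonine.

\begin{lemma}\label{gegen}
Let $n\in\{2,3\}$, $0\le\theta\le\pi/2$ and $s=k\theta$. Then
\[
Z_k(\cos\theta)\ge1-\frac{s^2}2\qquad\text{and}\qquad
|Z_k(\cos\theta)|\le1-\frac{\min(1,s^2)}{72}.
\]
\end{lemma}

\begin{proof}
The function $z(\theta)=Z_k(\cos\theta)$ is a trigonometric polynomial of degree
$k$ with $|z|\le1$, $z(0)=1$ and $z'(0)=0$. Bernstein's inequality
$|z''|\le k^2$ gives the first bound.

With $\Lambda=k(k+n-1)$, we have $z''+(n-1)\cot\theta\,z'+\Lambda z=0$. Hence
$\mathscr E=z^2+(z')^2/\Lambda$ satisfies
\[
\mathscr E'=-\frac{2(n-1)}{\Lambda}\cot\theta\,(z')^2\le0
\qquad\text{on }(0,\pi/2].
\]
For $0<\theta\le1/k$ we have $z\ge1/2$ and $\cot\theta\ge1/(2\theta)$, and
concavity of the sine gives
\[
-z'(\theta)=\Lambda\int_0^\theta z(t)\Big(\frac{\sin t}{\sin\theta}\Big)^{n-1}dt
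\ge\frac{\Lambda\theta}{2n}.
\]
On this interval, therefore,
$\mathscr E\le1-(n-1)\Lambda\theta^2/(8n^2)\le1-s^2/36$. By monotonicity,
$z^2\le\mathscr E\le1-\min(1,s^2)/36$ on $[0,\pi/2]$, and the second bound
follows.
\end{proof}

\begin{theorem}\label{low}
There is an absolute constant $q_*$ such that the conclusions of Theorem
\ref{sharp} hold for $n\in\{2,3\}$, $q_*\le q<\infty$ and every $k\ge1$.
\end{theorem}

\begin{proof}
As before, it suffices to show that real maximizers are zonal. Take $q>16$. The
letters $c$ and $C$ denote positive constants independent of $k$ and $q$.

For $g\in\Hk$, put $\|g\|_*=d_k^{1/2}\|g\|_2$. From \eqref{repro}, from
\eqref{sogge} at the exponent $16$, and from $d_k\ge k^{n-1}$, we obtain
\begin{equation}\label{basic}
\|g\|_\infty\le\|g\|_*,\qquad\int|g|^{16}\le Ck^{-n}\|g\|_*^{16}.
\end{equation}
Let $u$ be a real maximizer with $\|u\|_*=1$. Choose its sign and a point $e$ so
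that $a=u(e)=\|u\|_\infty$. Write $Z(x)=Z_k(x\cdot e)$ and
$s=k\arccos(x\cdot e)$. Integrating the first bound of Lemma \ref{gegen} over
$\{s\le q^{-1/2}\}$, we find
\begin{equation}\label{lower}
ck^{-n}q^{-n/2}\le\int|Z|^q\le\int|u|^q\le Ca^{q-16}k^{-n}.
\end{equation}
Since $a\le1$, it follows that $a\to1$ as $q\to\infty$, uniformly in $k$ and $u$.

Write $u=a(Z+h)$ and $\epsilon=\|h\|_*$. Both $h$ and its gradient on $\Sn$
vanish at $e$. By \eqref{repro}, $h$ is orthogonal to $Z$, so
$1+\epsilon^2=a^{-2}$. We may thus assume $q$ so large that $\epsilon\le1/144$.
Bernstein's inequality on the great circles through $e$, together with
\eqref{basic}, gives $|h|\le\epsilon\min(1,s^2)$. By Lemma \ref{gegen},
\begin{equation}\label{gap}
|Z|+|h|\le1-\frac{\min(1,s^2)}{144}\qquad\text{where }x\cdot e\ge0 .
\end{equation}

The average of $h$ over the rotations fixing $e$ is $h(e)Z=0$. Hence
$\int|Z|^{q-2}Zh=0$. Maximality of $u$ and Taylor's formula now yield
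\[
(1+\epsilon^2)^{q/2}\int|Z|^q\le\int|Z+h|^q
\le\int|Z|^q+\frac{q^2}2\int(|Z|+|h|)^{q-2}h^2 .
\]
The last integrand is even, so we need only estimate it where $x\cdot e\ge0$. By
\eqref{gap}, the region $s\le1$ contributes at most
\[
C\epsilon^2k^{-n}\int_0^\infty e^{-cqs^2}s^{n+3}\,ds
\le C\epsilon^2k^{-n}q^{-n/2-2}.
\]
By \eqref{gap}, H\"older's inequality and \eqref{basic}, the region $s>1$
contributes at most
\[
Ce^{-cq}\int(|Z|+|h|)^{14}h^2\le Ce^{-cq}\epsilon^2k^{-n}.
\]
Combining these bounds with \eqref{lower} and
$(1+\epsilon^2)^{q/2}\ge1+q\epsilon^2/2$, we arrive at
\[
q\,\epsilon^2\le C\big(1+q^{2+n/2}e^{-cq}\big)\epsilon^2 .
\]
For $q$ above an absolute constant this forces $\epsilon=0$, that is, $u=Z$.
\end{proof}

\section{High-dimensional asymptotics}\label{gauss}

The threshold in \eqref{range} is independent of $k$ and decreases to $3$ as
$n\to\infty$. Theorem \ref{sharp} therefore passes to the Gaussian limit.

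Let $\gamma_m$ be the standard Gaussian measure on $\R^m$. The $k$-th Wiener
chaos over $\R^m$ consists of the polynomials
\[
F=e^{-\Delta/2}P=\sum_{0\le j\le k/2}\frac{(-1)^j}{2^jj!}\,\Delta^jP ,
\]
where $P$ is homogeneous of degree $k$. The choice $P=x_1^k$ gives the Hermite
polynomial $H_k(x_1)$, whose $L^2$ norm is $\sqrt{k!}$.

\begin{corollary}\label{chaos}
Let $3\le q<\infty$ and $k,m\ge1$. Every $F$ in the $k$-th Wiener chaos over
$\R^m$ satisfies
\begin{equation}\label{chaosineq}
\|F\|_{L^q(\gamma_m)}\le
\frac{\|H_k\|_{L^q(\gamma_1)}}{\sqrt{k!}}\,\|F\|_{L^2(\gamma_m)} ,
\end{equation}
and equality holds for $F=H_k(x_1)$.
\end{corollary}

\begin{proof}
By continuity in $q$, we may assume that $q>3$. Write $F=e^{-\Delta/2}P$ with
$P\ne0$, and regard $P$ as a polynomial on $\R^N$ for large $N$. If $R$ is
homogeneous of degree $k-2j$, then
\[
\Delta\big(|x|^{2j}R\big)=2j(N+2k-2j-2)|x|^{2j-2}R+|x|^{2j}\Delta R .
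\]
It follows that
\[
P_N(x)=\sum_{0\le j\le k/2}
\frac{(-1)^j\,|x|^{2j}\,\Delta^jP(x)}{2^jj!\,\prod_{i=1}^j(N+2k-2i-2)}
\]
is harmonic and homogeneous of degree $k$. On the sphere $|x|^2=N$, it agrees
with a polynomial in $y=(x_1,\dots,x_m)$ whose coefficients converge to those of
$F$ as $N\to\infty$.

Under the uniform measure on that sphere, $y$ has a density proportional to
$(1-|y|^2/N)_+^{(N-m-2)/2}$. This density converges pointwise to that of
$\gamma_m$, and is at most $C_me^{-|y|^2/4}$ for large $N$. By homogeneity and
dominated convergence,
\[
\lim_{N\to\infty}
\frac{\|P_N\|_{L^q(\mathbb S^{N-1})}}{\|P_N\|_{L^2(\mathbb S^{N-1})}}
=\frac{\|F\|_{L^q(\gamma_m)}}{\|F\|_{L^2(\gamma_m)}} .
\]
When $P=x_1^k$, the harmonic $P_N$ is zonal. Hence $\mathbf Z(N-1,k,q)$ converges
to the constant in \eqref{chaosineq}. Condition \eqref{range} holds for all large
$N$, so \eqref{chaosineq} is the limit of \eqref{sharpineq}.
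\end{proof}

\end{document}
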